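\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\U}{\mathcal U}
\newcommand{\Lo}{\mathcal L}
\newcommand{\B}{\mathcal B}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\conc}{\operatorname{conc}}
\newcommand{\eqd}{\stackrel{d}{=}}

\title{Universal fluctuations beyond the intermediate disorder regime\\ for directed polymers on a hierarchical lattice}
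\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the directed polymer with vertex disorder on the diamond lattice with branching number $b\ge2$ and segment number $s\geq 2$. For $b\le s$, limit theorems for the partition function are known up to and inside a critical window of vanishing inverse temperatures. We prove a limit theorem in the whole range beyond that window. The centered logarithm of the partition function is of order $\gamma^{n-N(\beta)}$, where $n$ is the generation, $N(\beta)$ is explicit, and $\gamma\in(1,\sqrt s)$ depends only on $b$ and $s$. After rescaling it converges to a universal non-Gaussian law, the unique log-concave fixed point of the zero-temperature recursion of Derrida and Griffiths. For all $b$ and $s$, the same limit holds at every fixed temperature in the strong disorder phase, under a moment condition with optimal exponent. For $b=s$ we also determine the high-temperature asymptotics of the free energy up to a periodic factor.
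\end{abstract}

\section{Introduction}

A directed polymer is a random path whose law is tilted by a random environment, with strength set by an inverse temperature $\beta$. In \textit{weak disorder} the normalized partition function has a positive limit, and in \textit{strong disorder} it tends to zero. In strong disorder one expects its logarithm to fluctuate on the scale of a universal power of the system size, with a limit law that depends neither on $\beta$ nor on the distribution of the environment.

On the \textit{diamond hierarchical lattice} this expectation takes a concrete form. Derrida and Griffiths \cite{DG} and Cook and Derrida \cite{CD} predicted that the low-temperature phase is governed by a fixed point of the map that sends a law to the law of the maximum of $b$ sums of $s$ independent copies; see also \cite{MG}. As far as we know, neither the existence of the fluctuation exponent nor convergence to a fixed point has been proved. Lacoin and Moreno \cite{LM} showed that strong disorder holds for all $\beta>0$ when $b\le s$. They also gave lower bounds on the fluctuations in generation $n$, of order $(s/b)^{n/2}$ for $b<s$ and $\sqrt n$ for $b=s$.

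More is known when $\beta$ vanishes as $n$ grows. For $b<s$, Alberts, Clark and Koci\'c \cite{ACK} proved convergence of the partition function at $\beta=\widehat\beta(b/s)^{n/2}$. They asked whether the logarithm of the limit has a nontrivial rescaled limit as $\widehat\beta\to\infty$. For $b=s$ and $\beta=\widehat\beta/n$ they proved Gaussian limits when $\widehat\beta$ is at most a constant $\kappa_b$, and divergence of the variance when $\widehat\beta>\kappa_b$. Clark \cite{Cl1} and Clark and Lochridge \cite{CL} found the limit laws in the critical window around $\kappa_b$, and Clark \cite{Cl2} proved that these laws tend to zero at the far end of the window. In \cite{CL} an asymptotic formula for the free energy is derived formally. For the sharp order of the free energy on $\mathbb Z^2$, see \cite{BN}.

In this paper we find the limit law everywhere past the window. This covers all $\widehat\beta>\kappa_b$, answers the question from \cite{ACK}, and includes fixed temperatures. At fixed temperature the result holds throughout the strong disorder phase, also for $b>s$.

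The proof compares quantile differences, that is, it uses the dispersive order. Convolution with a log-concave law preserves this order \cite{LT,Kl}, which makes the zero-temperature map monotone on log-concave laws. The free energy of the polymer need not be log-concave and may be discrete. Our main tool is an isoperimetric inequality, similar in spirit to those for grids in \cite{BL}, which allows an arbitrary law to be compared with a log-concave one from both sides. The fixed point theorems of \cite{KKT} concern a different hierarchical recursion, in which a new multiplicative noise enters at every step.

Section~\ref{SecMain} states the results and Section~\ref{SecDef} sets up notation. Section~\ref{SecComp} contains the comparison estimates, and Section~\ref{SecLimit} proves a limit theorem for perturbations of the zero-temperature recursion. We apply it to the polymer in Section~\ref{SecPolymer}. Two technical proofs are postponed to Section~\ref{SecMisc}.

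\section{The Model and Main Results}\label{SecMain}

Fix integers $b,s\geq2$. The graph $D_0$ is an edge between two roots. We obtain $D_{n+1}$ from $D_n$ by replacing each edge with $b$ parallel branches of $s$ edges each. Let $\Gamma_n$ be the set of directed paths between the roots, so that $|\Gamma_n|=b^{(s^n-1)/(s-1)}$. The non-root vertices carry i.i.d.\ copies $\omega_v$ of a variable $\omega$ with mean zero and variance one. Put $\lambda(\beta)=\log\E e^{\beta\omega}$ and
$$Z_n(\beta)=\frac1{|\Gamma_n|}\sum_{\pi\in\Gamma_n}\exp\Big\{\beta\sum_{v\in\pi}\omega_v\Big\},\qquad \fp(\beta)=\lim_{n\to\infty}s^{-n}\,\E\log Z_n(\beta).$$
With independent copies on the right side,
\begin{equation}\label{Rec}
Z_{n+1}\eqd\frac1b\sum_{i=1}^bU_i,\qquad U_i=\prod_{j=1}^sZ_n^{(i,j)}\prod_{j=1}^{s-1}e^{\beta\omega_{i,j}}.
\end{equation}
If $\lambda(\beta)<\infty$, then $W_n(\beta)=Z_n(\beta)/\E Z_n(\beta)$ is a martingale, and we write $\ff(\beta)=\lambda(\beta)-\fp(\beta)$. We say that \textit{strong disorder} holds if $W_n(\beta)\to0$ almost surely, or if $\lambda(\beta)=\infty$.

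For $b\le s$ and $0<\beta\le1$, define the crossover generation
$$N(\beta)=\begin{cases}\dfrac{2\log(1/\beta)}{\log(s/b)},&b<s,\\[3mm]\dfrac{\kappa_b}\beta+\eta_b\log\dfrac1\beta,&b=s,\end{cases}\qquad\quad\kappa_b=\frac{\pi\sqrt b}{\sqrt2(b-1)},\quad\eta_b=\frac{b+1}{3(b-1)}.$$
The known results on the critical window can be stated together as follows.

\begin{theorem}[\cite{ACK,Cl2,CL}]\label{ThmOld}
Let $b\le s$ and $\lambda(\beta)<\infty$ for all $\beta>0$. There are mean-one laws $(\mathbf W_r)_{r\in\R}$ on $[0,\infty)$ such that $W_n(\beta_{n,r})\Rightarrow\mathbf W_r$. Here $n-N(\beta_{n,r})=r$ if $b<s$, while for $b=s$ any sequence with $n-N(\beta_{n,r})\to r$ is allowed. Moreover, $\mathbf W_r\Rightarrow1$ as $r\to-\infty$ and $\mathbf W_r\Rightarrow0$ as $r\to\infty$.
\end{theorem}

For $b<s$ this is \cite[Theorem 2.1 and Section 4.3]{ACK}, where $\mathbf W_r$ is called $L^{b,s}_x$ with $x=\frac{s-1}{s-b}(s/b)^r$. For $b=s$ it is the main theorem of \cite{CL} together with \cite[Proposition 5.1]{Cl2}, after a shift of $r$.

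We use the same symbol for a random variable and its law. The zero-temperature map is
$$\T X=\max_{1\le i\le b}\ \sum_{j=1}^sX^{(i,j)},$$
where the $X^{(i,j)}$ are independent copies of $X$. Let $d_p$ be the $L^p$ Wasserstein distance. Convergence in $d_2$ means convergence in law together with the first two moments.

\begin{theorem}[The fixed point]\label{ThmFP}
There is exactly one pair $(\gamma,\chi)$ such that $\gamma>0$, $\chi$ is a log-concave law with variance one, and $\T\chi\eqd\gamma\chi$. We have $1<\gamma<\sqrt s$. Put
$$p_*=\frac{\log(bs)}{\log\gamma}.$$
If $X$ has no atoms and $\E|X|^p<\infty$ for some $p>p_*$, then $\gamma^{-n}(\T^nX-ms^n)\to a\chi$ in $d_2$ for some $m\in\R$ and $a>0$.
\end{theorem}

The law $\chi$ is not Gaussian, because a maximum of independent Gaussians is not. Our main result continues Theorem~\ref{ThmOld} to the whole remaining range.

\begin{theorem}[$b\le s$, beyond the critical window]\label{ThmMain}
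Let $b\le s$. Assume that $\lambda(\beta)<\infty$ for all $\beta>0$ and that $\E|\omega|^p<\infty$ for some $p>p_*$. There is a function $\fa$ on $(0,1]$ such that, uniformly in $\beta\in(0,1]$,
$$\ff(\beta)\asymp s^{-N(\beta)},\qquad\fa(\beta)\asymp\gamma^{-N(\beta)},$$
and for every sequence $\beta_n\in(0,1]$ with $n-N(\beta_n)\to\infty$,
\begin{equation}\label{MainLimit}
\frac{\log W_n(\beta_n)+\ff(\beta_n)\,s^n}{\fa(\beta_n)\,\gamma^n}\ \longrightarrow\ \chi\qquad\text{in }d_2 .
\end{equation}
If instead $n-N(\beta_n)$ is bounded above, then $\log W_n(\beta_n)$ is bounded in $L^p$.
\end{theorem}

\begin{remark}
Take $b=s$ and $\beta_n=\widehat\beta/n$ with $\widehat\beta>\kappa_b$, and put $k_n=(1-\kappa_b/\widehat\beta)n-\eta_b\log n$. Then $-\log W_n$ is of order $b^{k_n}$, and its fluctuations are of order $\gamma^{k_n}$ with limit law $\chi$.
\end{remark}

\begin{corollary}\label{Cor}
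Under the assumptions of Theorem~\ref{ThmMain} the following hold.
\begin{enumerate}[i)]
\item There are $\mathfrak F(r)\asymp s^r$ and $\mathfrak A(r)\asymp\gamma^r$ such that $(\log\mathbf W_r+\mathfrak F(r))/\mathfrak A(r)\to\chi$ in $d_2$ as $r\to\infty$.
\item If $b=s$, there is a positive continuous function $\Pi$ of period one such that, as $\beta\searrow0$,
$$\ff(\beta)=\big(\Pi(N(\beta))+o(1)\big)\,\beta^{\eta_b\log b}\,b^{-\kappa_b/\beta}.$$
\end{enumerate}
\end{corollary}

\begin{remark}
Part (i) answers the question in \cite[Remark 2.3]{ACK}. For $b<s$ the order of $\ff$ was found in \cite{LM}, whereas for $b=s$ the bounds proved there are $e^{-C/\beta^2}\le\ff(\beta)\le Ce^{-c/\beta}$. Part (ii) is the formula derived formally in \cite{CL}, except that we do not prove that $\Pi$ is constant.
\end{remark}

\begin{theorem}[All $b$ and $s$, fixed temperature]\label{ThmFixed}
Suppose that strong disorder holds at $\beta>0$ and that $\E|\omega|^p<\infty$ for some $p>p_*$. Then there is $\fa(\beta)>0$ such that
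$$\frac{\log Z_n(\beta)-\fp(\beta)\,s^n}{\fa(\beta)\,\gamma^n}\ \longrightarrow\ \chi\qquad\text{in }d_2 .$$
Conversely, if $\gamma^{-n}(\log Z_n(\beta)-c_n)$ is tight for some $\beta>0$ and some constants $c_n$, then $\E(\omega^+)^p<\infty$ for all $p<p_*$.
\end{theorem}

\begin{remark}
In weak disorder $\log W_n$ converges almost surely, so the range of $\beta$ is optimal. In terms of the polymer length $s^n$, the fluctuation exponent is $\log\gamma/\log s\in(0,\frac12)$. The threshold $p_*$ corresponds to the five moments predicted for the $(1+1)$-dimensional polymer \cite{BBP}. We have no formula for $\gamma$, and we do not treat the borderline moment $p_*$.
\end{remark}

\section{Basic constructions, notation, and heuristics}\label{SecDef}

\subsection{Log-concave laws and the fixed point}

Let $F_X$ be the distribution function of $X$, let $Q_X(u)=\inf\{x:F_X(x)\ge u\}$, and let $X^\circ=X-\E X$. Recall that $d_p(X,Y)=\|Q_X-Q_Y\|_{L^p(0,1)}$ is the least value of $\|X-Y\|_p$ over all couplings. It is lower semicontinuous under weak convergence, and $d_p(\T X,\T Y)\le bs\,d_p(X,Y)$. A law is \textit{within $\epsilon$} of a class if it is at $d_p$-distance at most $\epsilon$ from some member. We also put
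$$\conc(X,l)=\sup_x\Pb[x<X<x+l].$$
Constants $c,C>0$ may change from line to line.

We use the following standard facts about laws on $\R$ with a log-concave density $f$ \cite{Bo1,Bo2,SW}. They are closed under convolution, have log-concave distribution functions and exponential tails, and satisfy a Poincar\'e inequality. The map $X\mapsto I_X=f\circ Q_X$ is a bijection from such laws with median zero onto the positive concave functions on $(0,1)$, with inverse $Q_X(u)=\int_{1/2}^u dv/I_X(v)$. In particular,
\begin{equation}\label{Cheeger}
f\ge c\min(F_X,1-F_X).
\end{equation}

\begin{definition}
A law is \textit{tame} if it has a log-concave density $f$ with
$$c|x|^{1+c}-C\le-\log f(x)\le C(1+|x|)^C\qquad\text{for all }x\in\R .$$
\end{definition}

Sums of independent tame variables are tame. By convexity, a tame density satisfies $|(\log f)'(x)|\le C(1+|x|)^C$, and its hazard rate $f/(1-F)$ is at least $cx^c$ for large $x$. The next lemma is proved in Section~\ref{SecMiscOne}.

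\begin{lemma}\label{LemExist}
There are $\gamma\in(1,\sqrt s\,]$ and a tame law $\chi$ with variance one such that $\T\chi\eqd\gamma\chi$.
\end{lemma}

We fix such a pair, define $p_*$ from it, and put $\hT=\gamma^{-1}\T$. Note that $p_*>2$.

\subsection{Comparison classes}

For tame $Y$ and arbitrary $X$, let $\phi_{X|Y}=Q_X\circ F_Y$. Up to its values at countably many points, this is the only nondecreasing map $\phi$ with $\phi(Y)\eqd X$.

\begin{definition}
Let $\phi=\phi_{X|Y}$. We write
\begin{itemize}
\item $X\in\U_Y(\epsilon,\tau)$ if $\phi(y+\tau)\le\phi(y)+\epsilon$ for all $y$;
\item $X\in\Lo_Y(\epsilon,\tau)$ if $\phi(y+\tau)\ge\phi(y)+\epsilon$ for all $y$;
\item $X\in\B_Y(B)$ if all difference quotients of $\phi$ lie in $[1,B]$.
\end{itemize}
We also put $\U[a,\tau]=\bigcup_{0<t\le\tau}\U_\chi(at,t)$ and $\Lo[a,\tau]=\bigcup_{0<t\le\tau}\Lo_\chi(at,t)$.
\end{definition}

Passing to a multiple of $t$, we may always take $t\in(\tau/2,\tau]$ in these unions. For $y<y'$, members of $\U[a,\tau]$ and $\Lo[a,\tau]$ satisfy, respectively,
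\begin{equation}\label{Macro}
\phi(y')-\phi(y)\le a(y'-y+\tau)\qquad\text{and}\qquad\phi(y')-\phi(y)\ge a(y'-y-\tau).
\end{equation}

\subsection{Heuristic motivation}

By (\ref{Rec}), whenever $\E|\omega|^p<\infty$,
\begin{equation}\label{Pseudo}
d_p(\log Z_{n+1},\T\log Z_n)\le\log b+bs\beta\|\omega\|_p .
\end{equation}
This error is small on the scale $\gamma^n$. However, a naive estimate multiplies an error of size $\epsilon$ by $s>\gamma$ at every step. The classes above avoid this loss: adding independent variables leaves the resolution $\epsilon$ unchanged, just as it preserves the span of a lattice distribution. Hence $\hT$ improves the resolution by a factor $\gamma$, which leaves room to absorb new errors.

\section{Comparison with the fixed point}\label{SecComp}

In the next two lemmas, $Y_1,Y_2$ are independent tame variables with densities $f_1,f_2$ and joint law $\mu$, and $Y=Y_1+Y_2$ has density $f_Y$.

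\subsection{An isoperimetric inequality}

A set $A\subset\R^2$ is a \textit{lower set} if it is preserved by decreasing either coordinate.

\begin{lemma}\label{LemIso}
Let $A$ be a lower set with $\mu(A)=F_Y(z)$, let $\tau>0$, and put $A_j=A+\tau e_j$. Let $\square_t=[t,t+\tau]\times[z-t,z-t+\tau]$ and $\Delta=\sup_t\mu(\square_t)$. Then
$$\mu(A_1\cap A_2)-\Delta\ \le\ F_Y(z+\tau)\ \le\ \mu(A_1\cup A_2)+\Delta .$$
\end{lemma}

\begin{proof}
The boundary of a lower set is null, so we may take $A$ closed. Let $H=\{y_1+y_2\le z\}$ and $H'=H+\tau e_1=H+\tau e_2$. The sets $P=A\setminus H$ and $M=H\setminus A$ have equal mass, which we may assume is positive. Write $P_t^l,P_t^r$ for the parts of $P$ in $\{y_1\le t\}$ and $\{y_1>t\}$, and likewise for $M$. The function
$$D(t)=\mu(P^l_t)-\mu(M^r_t)=\mu(M^l_t)-\mu(P^r_t)$$
is continuous and nondecreasing, and it changes sign. Let $t_0$ be a zero.

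Call $t$ a \textit{crossing} if $(t,z-t)\in\partial A$. Since $A$ is a lower set, at a crossing we have
\begin{equation}\label{Quad}
P_t^l\cup M_t^l\subset NW(t):=\{y_1\le t,\ y_2>z-t\},\qquad P_t^r\cup M_t^r\subset SE(t):=\{y_1>t,\ y_2\le z-t\}.
\end{equation}
Let $t_-\le t_0\le t_+$ be the nearest crossings. If $t_0$ is not a crossing, then the points $(t,z-t)$ with $t_-<t<t_+$ lie either all in the interior of $A$ or all outside $A$.

In the first case $M$ misses the strip $t_-<y_1<t_+$. Both $P^l_{t_0}$ and $P^r_{t_0}$ have positive mass, and $D(t_0)=0$ gives the same for $M^r_{t_0}$ and $M^l_{t_0}$. Hence $t_\pm$ are finite, and we put $(t',t'')=(t_+,t_-)$. In the second case $P$ misses the strip, $t_\pm$ are finite by the same argument, and we put $(t',t'')=(t_-,t_+)$. If $t_0$ is a crossing, put $t'=t''=t_0$. In every case (\ref{Quad}) shows that, for both $t=t_-$ and $t=t_+$ and up to null sets,
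\begin{equation}\label{QuadII}
P^l_t\subset NW(t'),\quad M^r_t\subset SE(t'),\quad M^l_t\subset NW(t''),\quad P^r_t\subset SE(t'').
\end{equation}

Let $r_j(y_j)=f_j(y_j+\tau)/f_j(y_j)$. These functions are nonincreasing, and $\mu(S+\tau e_j)=\int_Sr_j\,d\mu$. Fix $t\in\{t_-,t_+\}$ and drop it from the notation. We have
\begin{align*}
(A_1\cup A_2)\setminus H'&\supset(P^l+\tau e_1)\cup(P^r+\tau e_2),\\
H'\setminus(A_1\cup A_2)&\subset(M^l+\tau e_2)\cup(M^r+\tau e_1)\cup(\square\cap H').
\end{align*}
For the second line, note that a point $y$ of the left side has $y-\tau e_1,\,y-\tau e_2\in M$. If $y$ is in neither translate, then $y-\tau e_1\in M^l$ and $y-\tau e_2\in M^r$, so $y\in\square$ by (\ref{Quad}). For the same reason, the two translates in the first line overlap only inside $\square\setminus H'$. Using (\ref{QuadII}),
$$\mu(A_1\cup A_2)-\mu(H')+\Delta\ge\int_{P^l}r_1-\int_{M^r}r_1+\int_{P^r}r_2-\int_{M^l}r_2\ge\big(r_1(t')-r_2(z-t'')\big)D(t).$$
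The first factor on the right does not depend on $t$, and $D(t_-)\le0\le D(t_+)$. So the right side is nonnegative for one of the two choices of $t$.

In the same way,
\begin{align*}
(A_1\cap A_2)\setminus H'&\subset(P^l+\tau e_2)\cup(P^r+\tau e_1)\cup(\square\setminus H'),\\
H'\setminus(A_1\cap A_2)&\supset(M^l+\tau e_1)\cup(M^r+\tau e_2),
\end{align*}
where the last two translates overlap only inside $\square\cap H'$. Therefore
$$\mu(A_1\cap A_2)-\mu(H')-\Delta\le\int_{P^l}r_2-\int_{M^r}r_2+\int_{P^r}r_1-\int_{M^l}r_1\le\big(r_2(z-t')-r_1(t'')\big)D(t),$$
and one of the two choices of $t$ makes the right side nonpositive.
\end{proof}

\begin{lemma}\label{LemSum}
Fix $p\ge1$. The following hold for all small $\tau$, all $\epsilon>0$ and all independent $X_1,X_2$. Put $\phi=\phi_{X_1+X_2|Y}$, $\tau_\pm=\tau\pm\tau^{3/2}$ and $K=\log^2\tau$.
\begin{enumerate}[i)]
\item If $X_i\in\U_{Y_i}(\epsilon,\tau)$ for $i=1,2$, then $\phi(z+\tau_-)\le\phi(z)+\epsilon$ for $|z|\le K+1$, and $X_1+X_2$ is within $\epsilon\tau^2$ of $\U_Y(\epsilon,\tau_-)$.
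\item If $X_i\in\Lo_{Y_i}(\epsilon,\tau)$ for $i=1,2$, then $\phi(z+\tau_+)\ge\phi(z)+\epsilon$ for $|z|\le K+1$, and $X_1+X_2$ is within $\epsilon\tau^2$ of $\Lo_Y(\epsilon,\tau_+)$.
\end{enumerate}
Consequently, if $X_i\in\B_{Y_i}(B)$ for $i=1,2$, then $X_1+X_2\in\B_Y(B)$.
\end{lemma}

\begin{proof}
By tameness, $t\mapsto f_1(t)f_2(w-t)$ attains its maximum at a point with $|t|\le C(1+|w|)^C$, and near that point its logarithm has Lipschitz constant at most $C(1+|w|)^C$. Hence the maximum is at most $C(1+|w|)^Cf_Y(w)$. For $|z|\le K+1$ and small $\tau$, the density $f_Y$ varies by at most a factor two on $[z,z+2\tau]$. Thus $\Delta\le CK^C\tau^2f_Y(z)$, and
\begin{equation}\label{Slack}
F_Y(z+\tau_-)<F_Y(z+\tau)-\Delta,\qquad F_Y(z+\tau)+\Delta<F_Y(z+\tau_+).
\end{equation}
Let $\phi_i=\phi_{X_i|Y_i}$ and $g(y)=\phi_1(y_1)+\phi_2(y_2)$. Let $[y]_K$ be the point of $[-K,K]$ nearest to $y$.

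\medskip\noindent Part (i): The lower set $\{g\le\phi(z)\}$ has mass at least $F_Y(z)$. Intersecting it with a half-plane $\{y_1\le c\}$ if necessary, we get a lower set $A$ of mass exactly $F_Y(z)$. We have $g\le\phi(z)+\epsilon$ on $A_1\cup A_2$. By Lemma~\ref{LemIso} and (\ref{Slack}), this union has mass at least $F_Y(z+\tau_-)$, which is the first claim.

It follows that $\phi([Y]_K)\in\U_Y(\epsilon,\tau_-)$. Since $|\phi_i(y)-\phi_i(0)|\le\epsilon(1+|y|/\tau)$, and $\phi(0)$ is a quantile of $g$ at a fixed level, $\|\phi(Y)-\phi(0)\|_{2p}\le C\epsilon/\tau$. Therefore
$$\|\phi(Y)-\phi([Y]_K)\|_p\le C\frac\epsilon\tau\,\Pb[|Y|>K]^{1/(2p)}\le\epsilon\tau^2 .$$

\noindent Part (ii): Let $x<\phi(z)$. Then $\{g\le x\}$ has mass less than $F_Y(z)$, and we enlarge it to a lower set $A$ of mass $F_Y(z)$. By assumption $\{g\le x+\epsilon\}\subset A_1\cap A_2$. This set has mass less than $F_Y(z+\tau_+)$, so $\phi(z+\tau_+)>x+\epsilon$, which gives the first claim. Hence $\phi(Y)+\frac\epsilon\tau(Y-[Y]_K)\in\Lo_Y(\epsilon,\tau_+)$, and the added term has $L^p$ norm at most $\epsilon\tau^2$.

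\medskip
For the last assertion, use (i) with $\epsilon=B\tau$ and (ii) with $\epsilon=\tau$, and let $\tau\to0$.
\end{proof}

\subsection{Stability under perturbations}

\begin{proposition}\label{PropStab}
Let $p>p_*$. There are $C>0$ and $\theta,\tau_0\in(0,1)$, with $C\sqrt{\tau_0}\le\frac12$, such that the following hold whenever $\tau\le\tau_0$ and
$$d_p(X_{n+1},\hT X_n)\le\tau^2\gamma^{-n}\qquad\text{for all }n\ge0 .$$
\begin{enumerate}[i)]
\item If $X_0$ is within $\tau^2$ of $\U[1,\tau]$, then $X_n$ is within $C\tau^2\theta^{2n}$ of $\U[1+C\sqrt\tau,\tau\theta^n]$.
\item If $X_0$ is within $\tau^2$ of $\Lo[1,\tau]$, then $X_n$ is within $C\tau^2\theta^{2n}$ of $\Lo[1-C\sqrt\tau,\tau\theta^n]$.
\item If $d_p(X_0^\circ,\chi^\circ)\le\tau^2$, then $d_p(X_n^\circ,\chi^\circ)\le C\sqrt\tau$ for all $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $bs<\gamma^p$, we can choose $q>0$ such that
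$$\rho:=\gamma^{-1}\big(bs(1+q(bs)^p)\big)^{1/p}<1 .$$
Fix $\theta<1$ with $\theta^2>\rho$, and note that $\rho>1/\gamma$. We first record three estimates, for $a\in[\frac12,2]$ and small $\tau$.

\medskip\noindent(I) \textit{If $X\in\U[a,\tau]$, then $\hT X$ is within $C\tau^3$ of $\U[a+C\sqrt\tau,\theta\tau]$.}

Let $X\in\U_\chi(at,t)$, and let $S$ be the sum of $s$ independent copies of $\chi$. Apply Lemma~\ref{LemSum} $s-1$ times, using that $\U_Y(\epsilon,t)$ grows as $t$ decreases. The sum of $s$ copies of $X$ is then within $Ct^3$ of some $\phi(S)\in\U_S(at,t')$, where $|t'-t|\le Ct^{3/2}$. Moreover,
\begin{equation}\label{MaxStep}
\max_{1\le i\le b}\phi(S_i)=\phi\big(\max_{1\le i\le b}S_i\big)\eqd\phi(\gamma\chi).
\end{equation}
So $\hT X$ is within $Ct^3$ of $\U_\chi(at/\gamma,t'/\gamma)$, which proves (I).

\medskip\noindent(II) \textit{If $X\in\U[a,\tau]$ and $|X'-X|\le L$ almost surely, then $X'\in\U[a+4L/\tau,\tau]$.}

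Indeed, the quantile functions differ by at most $L$, and we may take $t>\tau/2$.

\medskip\noindent(III) \textit{If $X=X'+R$ with $\Pb[R\ne0]\le q$, then $d_p(\hT X,\hT X')\le\rho\|R\|_p$.}

Take $bs$ independent copies of $(X',R)$, and let $J$ be the number of nonzero $R_i$. The two maxima differ by at most $\sum|R_i|$, and $(\sum|R_i|)^p\le J^{p-1}\sum|R_i|^p$. Given $R_i\neq0$, we have $J=1$ except with probability at most $bsq$. Hence $\E(\sum|R_i|)^p\le bs(1+q(bs)^p)\E|R|^p$.

\medskip
Put $\tau_n=\tau\theta^n$ and $M=2/(\theta^2-\rho)$. Suppose that $X_n$ is within $M\tau_n^2$ of $\U[a_n,\tau_n]$, as is the case for $n=0$ with $a_0=1$. Split the coupling error according to whether its absolute value exceeds $L=q^{-1/p}M\tau_n^2$. By (II) and Markov's inequality, $X_n=X'+R$ with
$$X'\in\U[a_n+C\tau_n,\tau_n],\qquad\|R\|_p\le M\tau_n^2,\qquad\Pb[R\neq0]\le q .$$
By (I) and (III), $X_{n+1}$ is within
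$$\rho M\tau_n^2+C\tau_n^3+\tau^2\gamma^{-n}\le(\rho M+2)\tau_n^2=M\tau_{n+1}^2$$
of $\U[a_{n+1},\tau_{n+1}]$, where $a_{n+1}=a_n+C\sqrt{\tau_n}$. The increments sum to $O(\sqrt\tau)$, so the induction continues for small $\tau_0$ and proves (i).

The proof of (ii) is the same, with the slopes decreased instead of increased. Here one uses that $\Lo_Y(\epsilon,t)$ grows with $t$.

For (iii), translates of $\chi$ belong to both classes, so (i) and (ii) both apply. Let $\psi=\phi_{X_n|\chi}$, and let $\chi'$ be an independent copy of $\chi$. The two inequalities in (\ref{Macro}) give
$$\|\psi(\chi)-\psi(\chi')-(\chi-\chi')\|_p\le C\sqrt\tau .$$
Averaging over $\chi'$ proves (iii).
\end{proof}

\section{A limit theorem for perturbed zero-temperature recursions}\label{SecLimit}

\begin{theorem}\label{ThmGen}
For each $p>p_*$ there is $\epsilon_p>0$ with the following property. Fix $B,l>0$ and $0\le A\le\epsilon_pl$. Let $\mathfrak X$ be the set of sequences of laws $(X_n)_{n\ge0}$ such that
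$$\|X_0\|_p\le B,\qquad\conc(X_0,l)\le\epsilon_p,\qquad d_p(X_{n+1},\T X_n)\le A\quad\text{for all }n .$$
For each sequence in $\mathfrak X$, the limit $m=\lim s^{-n}\E X_n$ exists, and there is $a>0$ such that
$$d_2\big(\gamma^{-n}(X_n-ms^n),\,a\chi\big)\longrightarrow0 .$$
The convergence is uniform on $\mathfrak X$, and $|m|$, $a$ and $1/a$ are bounded on $\mathfrak X$.
\end{theorem}

We need a strict form of the comparison, which is proved in Section~\ref{SecMiscTwo}.

\begin{lemma}\label{LemStrict}
Suppose that $X\in\B_\chi(B)$ for some $B$, and that $X$ is not a translate of $\chi$. Then there is $\epsilon>0$ such that every weak limit point $X'$ of $(\hT^nX)^\circ$ satisfies $\phi_{X'|\chi}'\ge1+\epsilon$ almost everywhere.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{ThmGen}]
Put $\widehat X_n=\gamma^{-n}X_n$, so that $d_p(\widehat X_{n+1},\hT\widehat X_n)\le A\gamma^{-n}$. Fix $p'\in(p_*,p)$.

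\medskip\noindent\textit{Step 1: two-sided bounds.} The constant zero belongs to $\U[1,\tau_0]$. So Proposition~\ref{PropStab}(i) applies to $\tau_0^2\widehat X_n/\max(A,B)$. By (\ref{Macro}), the laws $\widehat X_n^\circ$ are bounded in $L^p$.

Choose $K$ with $\|\chi-[\chi]_K\|_p\le\tau_0^2$. Then choose $\epsilon_p\le\tau_0$ smaller than $\Pb[y\le\chi\le y+\tau_0]$ for all $|y|\le K+1$. The bound on $\conc(X_0,l)$ forces $\phi=\phi_{X_0|\chi}$ to satisfy $\phi(y+\tau_0)\ge\phi(y)+l$ for these $y$. Hence
$$\frac{\tau_0}l\phi(\chi)+\chi-[\chi]_K\in\Lo[1,\tau_0],$$
and Proposition~\ref{PropStab}(ii) applies to $\tau_0\widehat X_n/l$.

Let $\Omega$ be the set of $d_{p'}$-limit points of $\widehat X_n^\circ$. It is nonempty, compact, and invariant under $X\mapsto(\hT X)^\circ$. By (\ref{Macro}), for every $X\in\Omega$ the difference quotients of $\phi_{X|\chi}$ lie in an interval $[c,C]\subset(0,\infty)$ that depends only on $\mathfrak X$.

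\medskip\noindent\textit{Step 2: convergence of the centered laws.} The infimum of these difference quotients is an upper semicontinuous function on $\Omega$. It therefore attains a maximum $a\in[c,C]$ at some $X\in\Omega$. If $X\ne a\chi^\circ$, then Lemma~\ref{LemStrict}, applied to $X/a$, produces an element of $\Omega$ with a larger infimum. Hence $a\chi^\circ\in\Omega$.

Given a small $\tau$, choose $n_1$ such that
\begin{equation}\label{Restart}
d_{p'}(\widehat X_{n_1}^\circ,a\chi^\circ)<a\tau^2,\qquad A\gamma^{-n_1}\le a\tau^2 .
\end{equation}
Proposition~\ref{PropStab}(iii), with exponent $p'$, gives $d_{p'}(\widehat X_n^\circ,a\chi^\circ)\le C\sqrt\tau$ for all $n\ge n_1$. Thus $\widehat X_n^\circ\to a\chi^\circ$.

\medskip\noindent\textit{Step 3: uniformity.} Given sequences $X^{(i)}\in\mathfrak X$, pass to a subsequence such that $X^{(i)}_n$ converges in $d_{p'}$ for each $n$. By lower semicontinuity, the limit sequence belongs to $\mathfrak X$. Let $a$ be its constant, and choose $n_1$ for it as in (\ref{Restart}). Then (\ref{Restart}) holds for $X^{(i)}$ when $i$ is large. So $(\widehat X_n^{(i)})^\circ$ is within $C\sqrt\tau$ of $a\chi^\circ$ for all $n\ge n_1$, and in particular $|a^{(i)}-a|\le C\sqrt\tau$. As $\tau$ is arbitrary, the convergence in Step 2 is uniform.

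\medskip\noindent\textit{Step 4: the means.} Since $\E\T\chi^\circ=(\gamma-s)\E\chi$, we have, uniformly on $\mathfrak X$,
$$\E X_{n+1}-s\,\E X_n=\E\T X_n^\circ+O(A)=\gamma^n\big(a(\gamma-s)\E\chi+o(1)\big).$$
Divide by $s^{n+1}$ and sum. This shows that $m$ exists and is bounded, and that $\E X_n-ms^n=\gamma^n(a\,\E\chi+o(1))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmFP}]
If $X$ has no atoms, then $\conc(X,l)\to0$ as $l\to0$, and Theorem~\ref{ThmGen} applies with $A=0$. Applying it to a second log-concave solution gives uniqueness.

It remains to exclude $\gamma=\sqrt s$. Talagrand's inequality \cite{Ta}, in the Gaussian form of \cite[Theorem 5.1]{Ch}, states that a Lipschitz function $G$ of independent standard Gaussians satisfies
$$\Var G\le C\sum_e\frac{\|\partial_eG\|_2^2}{1+\log(\|\partial_eG\|_2/\|\partial_eG\|_1)} .$$
Take $G=\T^nX$ with $X$ standard Gaussian. This is the maximal weight of a path in $D_n$ with independent weights on the $(bs)^n$ edges. Each $\partial_eG$ is the indicator of an event of probability $b^{-n}$, so $\Var G\le Cs^n/n$. Since $\Var G\sim a^2\gamma^{2n}$, we get $\gamma<\sqrt s$.
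\end{proof}

\section{Results for the polymer model}\label{SecPolymer}

\subsection{Strong disorder spreads out the free energy}

In view of (\ref{Pseudo}), we need one generation in which $\log Z_n$ has a small concentration function. We obtain it from the overlap of two polymers. The link between strong disorder and overlap goes back to \cite{CH,CSY}.

\begin{proposition}\label{PropSpread}
There is $\epsilon_*=\epsilon_*(b,s)>0$ such that for all $K,l,\delta>0$ there is $M=M(b,s,K,l,\delta)$ with the following property. Suppose that, for some $m$ and some $a>0$,
\begin{equation}\label{Onset}
\Pb[Z_m>a]\le\epsilon_*,\qquad\E[Z_m;\ a<Z_m\le Ka]\ge2a .
\end{equation}
Then $\conc(\log Z_n,l)\le\delta$ for some $n\in[m,m+M]$.
\end{proposition}

\begin{proof}
Let $L$ be a large integer, and work first in $D_n$ with $n=m+L$. For a copy $e$ of $D_j$ in $D_n$, let $Z_e$ be its partition function, and let $\nu(e)$ be the Gibbs probability that the path passes through $e$. Then
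\begin{equation}\label{Odds}
\nu(e)=\frac{Z_eR}{Z_eR+R'},
\end{equation}
where $(R,R')$ is independent of the environment inside $e$. Define the nondecreasing functions
$$w_j(x)=b^{n-j}\,\E[\nu(e)\mid Z_e=x],\qquad\widetilde w_j(x)=b^{n-j}\,\E[\nu(e)^2\mid Z_e=x]\le w_j(x),$$
and put $q_j=\E\widetilde w_j(Z_j)$. By the symmetries of (\ref{Rec}), these do not depend on $e$, and $\E w_j(Z_j)=1$.

\medskip\noindent\textit{Step 1: uniform integrability.} Fix $\pi\in\Gamma_{n-j}$, viewed as a chain of $s^{n-j}$ copies of $D_j$. The variable $|\Gamma_{n-j}|\nu(\pi)$ is a probability density with respect to $\Pb$, and its relative entropy is at most $\log|\Gamma_{n-j}|\le s^{n-j}\log b$. By symmetry, its marginal density on each $Z_e$ with $e\in\pi$ is $w_j$. These $Z_e$ are independent, so superadditivity of relative entropy gives $\E[w_j\log w_j]\le\log b$. By the entropy inequality, for every event $S$,
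\begin{equation}\label{UI}
\E[w_j(Z_j);S]\le\frac{\log(2b)}{\log(1/\Pb[S])}.
\end{equation}

\noindent\textit{Step 2: the overlap is bounded below.} Choose $\epsilon_*$ so that the right side of (\ref{UI}) is at most $\frac14$ when $\Pb[S]\le\epsilon_*$. Then $w_m(a)\ge\E[w_m(Z_m);Z_m\le a]\ge\frac34$. Write $\nu_x$ for (\ref{Odds}) with $Z_e=x$. For $x\ge a$,
$$\nu_x\ge\frac xa\,\nu_a(1-\nu_x)\ge\frac xa(\nu_a-\nu_x^2).$$
Hence $w_m(x)\ge\frac xa(w_m(a)-\widetilde w_m(x))$. Integrating over $\{a<Z_m\le Ka\}$ gives $1\ge\frac32-Kq_m$, so $q_m\ge1/(2K)$.

\medskip\noindent\textit{Step 3: the upper tail is diffuse in some generation.} Write $Z_{j+1}=\frac1b\sum U_i$ as in (\ref{Rec}), and put $\sigma_i=U_i/\sum_kU_k$. A copy of $D_j$ on branch $i$ of a copy $e$ of $D_{j+1}$ has Gibbs probability $\nu(e)\sigma_i$. Therefore
$$q_{j+1}-q_j=\E\Big[\widetilde w_{j+1}(Z_{j+1})\Big(1-\sum_i\sigma_i^2\Big)\Big]\ge0 .$$
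Since $q_n=1$, there is $j\in[m,n)$ for which this difference is at most $1/L$.

Choose $\epsilon=\epsilon(b,K)\in(0,1)$ so that the right side of (\ref{UI}) is at most $1/(4K)$ when $\Pb[S]\le\epsilon$. Choose $y$ with $\Pb[Z_{j+1}>y]\le\epsilon\le\Pb[Z_{j+1}\ge y]$. From $q_{j+1}\ge1/(2K)$ we get $\widetilde w_{j+1}(y)\ge1/(4K)$. It follows that
$$\E\Big[1-\sum_i\sigma_i^2;\ Z_{j+1}\ge y\Big]\le\frac{4K}L,\qquad\Pb[U_1\ge y]\ge\frac\epsilon b .$$
Let $J$ be an interval. If $U_i\ge y$ and $\log U_i\in J$ for all $i$, then $Z_{j+1}\ge y$ and $1-\sum\sigma_i^2\ge2b^{-2}e^{-2|J|}$. Hence
\begin{equation}\label{Diffuse}
\Pb[U_1\ge y,\ \log U_1\in J]\le\big(2Kb^2e^{2|J|}/L\big)^{1/b}.
\end{equation}

\noindent\textit{Step 4: the best path uses the upper tail.} For $k\ge1$, write $Z_{j+k}=|\Gamma_k|^{-1}\sum_{\pi\in\Gamma_k}e^{H(\pi)}$. Here $H(\pi)$ is the sum of the variables $\log U$ of the $s^{k-1}$ branches of copies of $D_{j+1}$ used by $\pi$, plus the weights $\beta\omega_v$ of the vertices joining these branches. Then
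$$0\le\max_\pi H(\pi)-\log Z_{j+k}\le\log|\Gamma_k| .$$
Let $\pi^*$ be the first maximizer in a fixed ordering of $\Gamma_k$. The event $\{\pi^*=\pi\}$ is increasing in the variables $U$ along $\pi$. By Harris' inequality, summed over $\pi$, the probability that $U<y$ on every branch of $\pi^*$ is at most $(1-\epsilon/b)^{s^{k-1}}$. Otherwise some branch of $\pi^*$ has $U\ge y$. We take a union bound over paths and branches, condition on all other variables, and apply (\ref{Diffuse}):
$$\conc(\log Z_{j+k},l)\le(1-\epsilon/b)^{s^{k-1}}+|\Gamma_k|\,s^{k-1}\big(2Kb^2e^{2l}|\Gamma_k|^2/L\big)^{1/b}.$$
Choose first $k$ and then $L$ to make this at most $\delta$, and put $M=L+k$.
\end{proof}

When $\lambda(\beta)<\infty$, condition (\ref{Onset}) follows from
\begin{equation}\label{OnsetII}
\Pb[W_m>\tfrac14]\le\epsilon_*,\qquad\E[W_m;\ W_m>K/4]\le\tfrac14,
\end{equation}
by taking $a=\frac14\E Z_m$.

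\subsection{The case of fixed temperature}

\begin{proof}[Proof of Theorem~\ref{ThmFixed}]
If $W_n\to0$, then (\ref{OnsetII}) holds for some $m$ and $K$. If $\lambda(\beta)=\infty$, then $\E Z_1=\infty$, and (\ref{Onset}) holds with $m=1$, large $a$ and large $K$. Let $A$ be the right side of (\ref{Pseudo}), and let $l=A/\epsilon_p$. Proposition~\ref{PropSpread} gives $n_0$ with $\conc(\log Z_{n_0},l)\le\epsilon_p$. The limit now follows from Theorem~\ref{ThmGen} applied to $(\log Z_{n_0+k})_{k\ge0}$.

For the converse, put $T_n(x)=\Pb[\log Z_n-c_n>x]$ and fix a small $\epsilon>0$. Tightness and (\ref{Rec}) give $c_{n+1}-sc_n=O(\gamma^n)$. So there is $K$ such that, for all $n\ge1$,
$$T_n(K\gamma^n)\le\frac\epsilon{bs},\qquad\Pb\Big[\log\frac{U_1}{bZ_n^{(1,1)}}\ge c_{n+1}-c_n-K\gamma^n\Big]\ge1-\epsilon .$$
Let $x\ge0$ and $T=T_n(x+K\gamma^n)$. Any one of the $bs$ variables $Z_n^{(i,j)}$ can make $Z_{n+1}$ large, so Bonferroni's inequality gives
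$$T_{n+1}(x)\ge bs(1-\epsilon)T-(bsT)^2\ge bs(1-2\epsilon)T .$$
By iteration, $T_1(C\gamma^n)\le(bs(1-2\epsilon))^{1-n}$. Since $T_1(x)\ge c\,\Pb[\beta\omega>x+C]$, we obtain $\E(\omega^+)^p<\infty$ whenever $\gamma^p<bs(1-2\epsilon)$.
\end{proof}

\subsection{The case of $b\le s$ and varying temperature}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
For convex $\psi$, the quantity $\E\psi(W_n(\beta))$ is nondecreasing in $n$ by the martingale property. It is also nondecreasing in $\beta$. Indeed, for two values of $\beta$ the weights $e^{\beta\omega-\lambda(\beta)}$ have equal means and cross once, so they are ordered in the convex order, and $W_n$ is affine in each weight.

In Theorem~\ref{ThmOld} all the laws have mean one, so expectations of Lipschitz functions converge. Also, $N$ is decreasing. Thus, for convex Lipschitz $\psi$, if $\beta\to0$ with $r_1+1\le n-N(\beta)\le r_2-1$, then
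\begin{equation}\label{Sandwich}
\E\psi(\mathbf W_{r_1})-o(1)\le\E\psi(W_n(\beta))\le\E\psi(\mathbf W_{r_2})+o(1).
\end{equation}
Taking logarithms in the recursion for $W_n$ gives, for all $\beta\le1$,
\begin{equation}\label{PseudoII}
d_p(\log W_{n+1},\T\log W_n)\le A:=\log b+bs\big(\|\omega\|_p+\lambda(1)\big).
\end{equation}

\noindent\textit{Step 1: moments up to the window.} We claim that for each $r$,
\begin{equation}\label{LogMom}
\sup\big\{\|\log W_n(\beta)\|_p:\ \beta\le1,\ n\le N(\beta)+r\big\}<\infty .
\end{equation}
By (\ref{PseudoII}), it suffices to prove this for small $\beta$ and one very negative $r$. The positive part is controlled by $\E W_n=1$. For the negative part, normalize the $U_i$ in (\ref{Rec}) to have mean one. Then
$$(\log W_{n+1})^-\le\log b+1+(\log U_1)^-\mathbf 1\{U_2<1/e\}.$$
Use (\ref{Sandwich}) with $\psi(x)=|x-1|$, together with monotonicity in $n$. For very negative $r$ and small $\beta$, it makes $\E|W_n-1|$, and hence $\E|U_2-1|$, as small as we wish for all $n\le N(\beta)+r$. In particular we can arrange that $s\,\Pb[U_2<1/e]^{1/p}\le\frac12$. Then
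$$\|(\log W_{n+1})^-\|_p\le C+\tfrac12\|(\log W_n)^-\|_p,$$
which proves (\ref{LogMom}) and the last assertion of the theorem.

\medskip\noindent\textit{Step 2: the limit.} Use the lower bound in (\ref{Sandwich}) with $\psi(x)=-\min(x,\frac14)$ and large $r_1$. Then use the upper bound with $\psi(x)=(x-K/8)^+$ and large $K$. This shows that, for all $\beta$ up to some $\beta_1>0$, condition (\ref{OnsetII}) holds with a fixed $K$ and some $m=N(\beta)+O(1)$. For $\beta\in[\beta_1,1]$ the same is true by monotonicity in $\beta$: use the $m$ belonging to $\beta_1$, and choose $K$ according to $W_m(1)$.

Proposition~\ref{PropSpread} now gives $n_0=N(\beta)+O(1)$ with $\conc(\log W_{n_0},A/\epsilon_p)\le\epsilon_p$. By (\ref{PseudoII}) and (\ref{LogMom}), the sequences $X_k=\log W_{n_0+k}(\beta)$, for $\beta\le1$, all belong to one set $\mathfrak X$. Let $m(\beta)$ and $a(\beta)$ be their constants in Theorem~\ref{ThmGen}. Then $\ff(\beta)=-m(\beta)s^{-n_0}$, and (\ref{MainLimit}) holds with $\fa(\beta)=a(\beta)\gamma^{-n_0}$.

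\medskip\noindent\textit{Step 3: the order of $\ff$.} Only the lower bound remains. Since $\Pb[\chi>1]>0$ and the convergence is uniform, there is $c>0$ such that $\Pb[X_k>m(\beta)s^k+c\gamma^k]\ge c$ for all large $k$ and all $\beta$. On the other hand, $\Pb[X_k>x]\le e^{-x}$. Hence $m(\beta)s^k+c\gamma^k\le\log(1/c)$. For one fixed large $k$ this gives $m(\beta)\le-s^{-k}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
Part (i): By (\ref{LogMom}), $\log W_n(\beta_{n,r})\to\log\mathbf W_r$ in $d_2$. Let $\mathfrak F(r)$ and $\mathfrak A(r)$ be the limits of $s^n\ff(\beta_{n,r})$ and $\gamma^n\fa(\beta_{n,r})$ along a common subsequence. They are of order $s^r$ and $\gamma^r$. Since (\ref{MainLimit}) holds for all admissible sequences, the $d_2$-error there is small uniformly when $n-N(\beta)$ is large. This bound passes to the limit.

\medskip\noindent Part (ii): Let $\beta_i\to0$ and $n_i-N(\beta_i)\to r$. For fixed $k$, Theorem~\ref{ThmOld} and (\ref{LogMom}) give $\E\log W_{n_i+k}(\beta_i)\to\E\log\mathbf W_{r+k}$. By Theorem~\ref{ThmMain},
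$$\big|b^{-k}\,\E\log W_{n_i+k}(\beta_i)+b^{n_i}\ff(\beta_i)\big|\le C(\gamma/b)^k$$
for large $k$, uniformly in $i$. Therefore
$$b^{n_i}\ff(\beta_i)\longrightarrow\mathfrak F(r)=-\lim_{k\to\infty}b^{-k}\,\E\log\mathbf W_{r+k}>0 .$$
We have $\mathfrak F(r+1)=b\,\mathfrak F(r)$. Since the limit holds along every such sequence, a diagonal argument shows that $\mathfrak F$ is continuous. The claim follows with $\Pi(x)=b^x\mathfrak F(-x)$, by compactness of $\R/\mathbb Z$.
\end{proof}

\section{Miscellaneous proofs}\label{SecMisc}

\subsection{Proofs from Section~\ref{SecDef}}\label{SecMiscOne}

\begin{proof}[Proof of Lemma~\ref{LemExist}]
If $X$ is log-concave, then so is the sum $S$ of $s$ copies. So is $\T X$, whose density is $bF_S^{b-1}f_S$. The positive concave functions $I$ on $(0,1)$ with $I(\frac12)=1$ form a convex set, which is compact for locally uniform convergence. On this set, the formula for $Q_X$ identifies locally uniform convergence with weak convergence of the median-zero laws. Hence $I_X\mapsto I_{\T X}/I_{\T X}(\frac12)$ is continuous. The Schauder--Tychonoff theorem gives a log-concave $X$ with $\T X\eqd\gamma X+c_0$ for some $\gamma>0$ and $c_0\in\R$.

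The variable $\T^nX$ is a Lipschitz function of independent copies of $X$, with squared gradient $s^n$ almost everywhere. The tensorized Poincar\'e inequality gives $\gamma^{2n}\le Cs^n$, so $\gamma\le\sqrt s$. Since $\gamma\neq s$, an affine change of $X$ produces $\chi$ with variance one and $\T\chi\eqd\gamma\chi$.

The function $\Lambda(t)=\log\E e^{t\chi}$ satisfies
\begin{equation}\label{Lap}
\Lambda(\gamma t)\le s\Lambda(t)+\log b\quad(t\in\R),\qquad\Lambda(\gamma t)\ge s\Lambda(t)\quad(t\ge0).
\end{equation}
If $\Lambda(t)<-\frac{\log b}{s-1}$ for some $t$, then $\Lambda(\gamma^kt)\le-cs^k$ for all $k$. This contradicts Jensen's inequality $\Lambda(\gamma^kt)\ge\gamma^kt\,\E\chi$. So $\Lambda$ is bounded below, and since $\chi$ has no atoms, both $\Pb[\chi>0]$ and $\Pb[\chi<0]$ are positive.

It follows that $\Lambda$ tends to $+\infty$ at the right end of its domain. When that end is a finite $t_*$, this is because log-concavity makes the density at least $ce^{-t_*x}$ for large $x$. Choose $t>0$ with $0<\Lambda(t)<\infty$. If $\gamma\le1$, convexity would give $\Lambda(\gamma t)\le\Lambda(t)$, contradicting (\ref{Lap}). Thus $\gamma>1$.

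Iterating (\ref{Lap}) now gives $\Lambda(t)\le C(1+|t|)^{\log s/\log\gamma}$, so $\Pb[|\chi|>x]\le C\exp(-cx^{1+c})$. In the other direction, the fixed point equation gives
$$\Pb[\chi>sx/\gamma]\ge\Pb[\chi>x]^s,\qquad\Pb[\chi<sx/\gamma]\ge\Pb[\chi<x]^{bs}.$$
Iterating from a small positive and a small negative $x$ shows that both tails are at least $\exp(-C(1+|x|)^C)$. The upper bound passes to the density by unimodality, and the lower bound by (\ref{Cheeger}). Hence $\chi$ is tame.
\end{proof}

\subsection{Proofs from Section~\ref{SecLimit}}\label{SecMiscTwo}

Let $\B_Y(B;\epsilon,\delta)$ be the set of $X\in\B_Y(B)$ such that $\phi_{X|Y}'\ge1+\epsilon$ almost everywhere on $\{\delta\le F_Y\le1-\delta\}$.

\begin{lemma}\label{LemGain}
Let $Y_1,Y_2$ be independent and tame, let $Y=Y_1+Y_2$, and let $X_i\in\B_{Y_i}(B)$ be independent.
\begin{enumerate}[i)]
\item If $X_1$ is not a translate of $Y_1$, then for each $\delta>0$ there is $\epsilon>0$ with $X_1+X_2\in\B_Y(B;\epsilon,\delta)$.
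\item If $X_i\in\B_{Y_i}(B;\epsilon,\delta)$ for $i=1,2$ and $\delta$ is small, then
$$X_1+X_2\in\B_Y\Big(B;\ \epsilon(1-\zeta(\delta)),\ \frac\delta{2b}\Big),\qquad\zeta(\delta)=C\exp\{-c(\log1/\delta)^c\}.$$
The constants and the threshold for $\delta$ depend only on $Y_1,Y_2,B$ and $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $X_i=\phi_i(Y_i)$, and translate so that $\phi_i(0)=0$. Let $g(y)=\phi_1(y_1)+\phi_2(y_2)$ and $\phi=\phi_{X_1+X_2|Y}$. By Lemma~\ref{LemSum}, $1\le\phi'\le B$. The density $h_i$ of $X_i$ is bounded below on compact sets and satisfies $h_i(x)\le Ce^{-c|x|}$. The density $h=h_1*h_2$ satisfies $h(\phi(z))\phi'(z)=f_Y(z)$.

We first construct a vector field, which is the infinitesimal form of the monotone coupling given by Efron's theorem \cite{Ef}. Let $\ell_i=(\log f_i)'$ and $\ell=(\log f_Y)'$. For $z=y_1+y_2$, define
\begin{align*}
V_1(y)&=\int_{-\infty}^{y_1}\big(\ell(z)-\ell_2(z-t)\big)f_1(t)f_2(z-t)\,dt,\\
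V_2(y)&=\int_{-\infty}^{y_1}\big(\ell_1(t)-\ell(z)\big)f_1(t)f_2(z-t)\,dt .
\end{align*}
In each integral the first factor is nonincreasing and nonconstant in $t$, and the integral over all of $\R$ is zero. Hence $V_1$ and $V_2$ are positive. They are continuous, their sum is $f=f_1(y_1)f_2(y_2)$, and in the sense of distributions
$$\operatorname{div}V=(\partial_1-\partial_2)V_1+\partial_2f=\ell(y_1+y_2)f .$$
Put $\alpha=V_1/f\in(0,1)$. Integration by parts against smooth nonincreasing functions of $g$ gives, for almost every $x=\phi(z)$,
$$h(x)\,\E\big[\alpha\phi_1'(Y_1)+(1-\alpha)\phi_2'(Y_2)\bigm|g=x\big]=\E[\ell(Y);\ g\le x]\le\E[\ell(Y);\ Y\le z]=f_Y(z).$$
The inequality holds because $\ell$ is nonincreasing and the two events have the same probability. Therefore
\begin{equation}\label{Slope}
\phi'(z)\ge\E\big[\alpha\phi_1'(Y_1)+(1-\alpha)\phi_2'(Y_2)\bigm|g=x\big].
\end{equation}
Given $g=x$, the variable $Y_1$ has density $f_1(y_1)h_2(x-\phi_1(y_1))/h(x)$.

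\medskip\noindent Part (i): This density and $\alpha$ are bounded below on compact sets, and $\phi_1'>1$ on a set of positive measure. So (\ref{Slope}) bounds $\phi'-1$ below on each compact set.

\medskip\noindent Part (ii): Let $u=\Pb[g\le x]$ lie in $[\delta/(2b),1-\delta/(2b)]$. By (\ref{Cheeger}),
\begin{equation}\label{hLow}
h(x)\ge c\min(u,1-u)\ge c\delta .
\end{equation}
Define $K$ by $\Pb[Y_1>K]=\delta$. Tameness gives $K\ge c(\log1/\delta)^c$. By (\ref{Slope}), it suffices to show that $\Pb[Y_1>K\mid g=x]\le Ce^{-cK^c}$, because the other three tails are handled by reflection and by exchanging the indices.

Let $M=K^{c'}$ for a small $c'>0$. The probability in question is $\E[h_2(x-X_1);\,Y_1>K]/h(x)$. By (\ref{hLow}), the part with $|x-X_1|>M$ contributes at most $Ce^{-cM}$.

The remaining part vanishes unless $x\ge\phi_1(K)-M$. In that case $u\ge\frac12$, and by (\ref{hLow}) its contribution is at most
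$$C\,\frac{\Pb[X_1\ge x-M]}{\Pb[X_1+X_2>x]}\le C\,\frac{\Pb[X_1\ge x-M]}{\Pb[X_1>x-2M]}\cdot\frac1{\Pb[Y_2>2M]} .$$
The preimages of $x-2M$ and $x-M$ under $\phi_1$ are at least $K-3M\ge K/2$, and they are at least $1/B$ apart. The hazard rate of $Y_1$ there is at least $cK^c$, so the first ratio on the right is at most $e^{-cK^c}$. The second is at most $e^{CM^C}$. Taking $c'$ small enough completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{LemStrict}]
Let $S$ be the sum of $s$ copies of $\chi$. Since $F_\chi(y)=F_S(\gamma y)^b$, the condition $\delta/2\le F_\chi(y)\le1-\delta/2$ implies $\delta/(2b)\le F_S(\gamma y)\le1-\delta/(2b)$. Apply Lemma~\ref{LemGain} to the successive partial sums, and then use (\ref{MaxStep}).

Part (i) shows that for each $\delta>0$ there is $\epsilon>0$ with $\hT X\in\B_\chi(B;\epsilon,\delta)$. Part (ii) shows that, for small $\delta$,
$$\hT\,\B_\chi(B;\epsilon,\delta)\subset\B_\chi\big(B;\ \epsilon(1-s\zeta(\delta)),\ \delta/2\big).$$
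Choose $\delta$ so small that $s\sum_{k\ge0}\zeta(2^{-k}\delta)\le\frac12$. Then $\hT^{n+1}X\in\B_\chi(B;\epsilon/2,2^{-n}\delta)$ for all $n$. The maps $\phi$ of these laws are $B$-Lipschitz, so after centering they converge locally uniformly along any weakly convergent subsequence. Every limit has slope at least $1+\epsilon/2$ on all of $\R$.
\end{proof}

\end{document}
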